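\documentclass[11pt,reqno]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\newtheorem{MainCor}[Main]{Corollary}
\newtheorem{Pro}{Proposition}[section]
\newtheorem{Lem}[Pro]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[Pro]{Definition}
\newtheorem{Rem}[Pro]{Remark}
\newtheorem*{Prbm}{Problem}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\cM}{\mathcal M}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Rigidity of integrable standard-like maps]{Rigidity of integrable standard-like maps\\ via complex invariant curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

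\begin{document}

\begin{abstract}
We study the integrability of the Frenkel--Kontorova equation
\[
x_{n+1}-2x_n+x_{n-1}=V'(x_n),
\]
where $V$ is a periodic $C^1$ potential. Suppose that the associated map of the torus has a first integral which, as a function of the momentum, is analytic and has exactly two critical points, both non-degenerate. We prove that $V$ belongs to the explicit family found by Suris. No smallness of $V$ and no algebraic form of the integral are assumed. This settles the analogue of Birkhoff's conjecture for standard-like maps within this class of integrals. The proof fills a complexification of the phase space with solutions of the complex Burgers equation, and continues these solutions through the resonance zones.
\end{abstract}

\maketitle

\section{Introduction}

Let $\T=\R/2\pi\Z$ and $V\in C^1(\T)$. The equilibria of the Frenkel--Kontorova chain with potential $V$ are the solutions of
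\begin{equation}\label{FK}
x_{n+1}-2x_n+x_{n-1}=V'(x_n).
\end{equation}
They are the orbits of the \emph{standard-like map}
\begin{equation}\label{map}
F(a,b)=(b,f(b)-a),\qquad f(x)=2x+V'(x),
\end{equation}
which descends to an area-preserving map of $\T^2$. Here $a$ is the position and $b-a$ is the momentum. The choice $V=k\cos x$ gives the standard map.

Suris \cite{Suris} discovered a four-parameter family of periodic potentials for which $F$ has an analytic first integral. These maps are trigonometric relatives of McMillan's maps \cite{McM}, and they play the role that ellipses play among convex billiards. The counterpart of Birkhoff's conjecture is the following question.

\begin{Prbm}
\emph{Is every integrable standard-like map a Suris map?}
\end{Prbm}

We recall what is known. Suris obtained his list by classifying families with a small parameter whose integral has a prescribed dependence on that parameter. Non-constant entire potentials are excluded by the splitting of separatrices, see \cite{Ushiki,DR}. If invariant graphs foliate the whole phase space, an argument of Hopf type shows that $V$ is constant \cite{BMacK}. That argument does not reach the non-trivial Suris maps, because they have islands. Fierobe and Tsodikovich \cite{FT} recently proved local rigidity near Suris potentials of small eccentricity, and Helfter \cite{Helfter} obtained generic local rigidity results for Mather's $\beta$-function in the KAM regime. Thus, as far as we know, the Suris family has been characterized only perturbatively or under an ansatz for the integral.

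Much more is known for billiards. There are local results near ellipses \cite{ADK,KS}, global results for centrally symmetric tables \cite{BM} and for polynomial integrals \cite{Glu}, and a proof of the near-boundary conjecture has been announced in \cite{OpenAI}. A convex billiard is always nearly integrable close to its boundary. A standard-like map with a large potential has no such regime.

The paper has two aims.
\begin{enumerate}
\item[\bf(I)] We answer the problem affirmatively, for potentials of arbitrary size, when the first integral is analytic and unimodal in the momentum (Theorem \ref{thmA}).
\item[\bf(II)] We show that this rigidity comes from a filling of the complexified phase space by complex invariant curves (Theorem \ref{thmC}).
\end{enumerate}
We do not solve the problem in full. Unimodality rules out island chains of period three or more, and the problem remains open for integrals that are not unimodal or are only smooth.

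\section{Main results}

\subsection{Part I: Rigidity}
\subsubsection{Hypotheses}
A \emph{first integral} is a continuous function $I:\T^2\to\R$ with $I\circ F=I$, that is,
\begin{equation}\label{inv}
I(a,b)=I(b,f(b)-a).
\end{equation}
We use two conditions, both of which concern only the dependence on the momentum.
\begin{itemize}
\item[\bf(H1)] (Analyticity) The functions $I(a,\cdot)$, $a\in\T$, extend to uniformly bounded holomorphic functions on a common strip $\{|\im b|<s\}$.
\item[\bf(H2)] (Unimodality) Each function $I(a,\cdot)$ has exactly two critical points on $\T$, and they are non-degenerate.
\end{itemize}
Nothing is assumed about the number or the degeneracy of the critical points of $V$.

\subsubsection{The Suris family}
We call $V$ a \emph{Suris potential} if
\begin{equation}\label{suris}
V'(x)=-2\arg R(e^{ix}),\qquad R(z)=1+\alpha z+\beta z^2,
\end{equation}
where $\alpha,\beta\in\C$, the polynomial $R$ has no zero in the closed unit disc, and $\arg R(0)=0$. In this case
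\[
\begin{aligned}
I_{\alpha,\beta}(a,b)&:=\re\big(e^{i(b-a)}+\alpha(e^{ia}+e^{ib})+\beta e^{i(a+b)}\big)\\
&\phantom{:}=|R(e^{ia})|\cos\big(b-\tfrac12f(a)\big)+\re(\alpha e^{ia}).
\end{aligned}
\]
The first expression is symmetric in $(a,b)$, and the second is invariant under $b\mapsto f(a)-b$. Hence $I_{\alpha,\beta}$ is a first integral, and it satisfies {\bf(H1)}--{\bf(H2)}.

\subsubsection{The classification}
Our main result is the converse.

\begin{Main}\label{thmA}
Let $V\in C^1(\T)$. The map $F$ has a first integral $I$ satisfying {\bf(H1)}--{\bf(H2)} if and only if $V$ is a Suris potential. If $V$ is not constant, every such $I$ is a function of $I_{\alpha,\beta}$.
\end{Main}

Condition {\bf(H2)} is open in the $C^2$ topology. We therefore obtain a local statement at every Suris map, whatever its eccentricity.

\begin{MainCor}
Each $I_{\alpha,\beta}$ has a neighborhood $\mathcal U$ in $C^2(\T^2)$ such that every standard-like map with a real-analytic first integral in $\mathcal U$ is a Suris map.
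\end{MainCor}

\begin{Rem}
A single invariant curve carries no such rigidity. If $\phi$ lifts any orientation-preserving analytic circle diffeomorphism, then $f=\phi+\phi^{-1}$ defines a standard-like map which preserves the graph of $\phi$.
\end{Rem}

\subsection{Part II: Complex invariant curves}
Between two kicks, the velocity field of an invariant graph solves Burgers' equation. We consider solutions with values in the upper half-plane $\HH$, for which this equation is elliptic.

\begin{defn}
Let $V$ be real-analytic. A \emph{complex curve} is a function $P:\T\times[0,1]\to\HH$, of class $W^{1,p}$ for some $p>2$, such that
\begin{equation}\label{burgers}
P_t+PP_x=0\quad\text{a.e.},\qquad P(x,0)=P(x,1)+V'(x).
\end{equation}
We set
\[
\delta_P(x)=P(x,0)-\tfrac12V'(x),\qquad \zeta_P(x)=-\cos\delta_P(x),
\]
and call $\zeta_P$ the \emph{trace} of $P$. We denote by $\cM$ the set of complex curves with $0<\re\delta_P<\pi$ everywhere.
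\end{defn}

The function $-\cos$ maps the half-strip $\{0<\re\delta<\pi,\ \im\delta>0\}$ conformally onto $\HH$. It sends the base to $[-1,1]$, which represents the real phase space, and the two sides to the rest of $\R$.

\begin{Main}\label{thmC}
Suppose that $F$ has a first integral satisfying {\bf(H1)}--{\bf(H2)}. Then $V$ is real-analytic, and for each $x\in\T$ the map $P\mapsto\zeta_P(x)$ is a bijection from $\cM$ onto $\HH$. Moreover, there are functions $A:\T\to(0,\infty)$ and $B:\T\to\R$ such that
\begin{equation}\label{affine}
\zeta_P(x)=A(x)\,\zeta_P(0)+B(x)\qquad\text{for all }P\in\cM,\ x\in\T.
\end{equation}
\end{Main}

\begin{Rem}[Origin of the tools]
Invariant curves with complex rotation numbers were constructed perturbatively by Carminati, Marmi and Sauzin \cite{CMS}, and for billiards in \cite{FKT}. The complex Burgers equation is familiar from matrix models and limit shapes \cite{Mat,KO}. Filling a complex surface by pairwise disjoint holomorphic curves is a method of Gromov \cite{Gromov}, and LeBrun and Mason \cite{LM} used holomorphic discs to prove rigidity for geodesic flows.

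The difficulty here is that ellipticity is lost when a complex curve approaches the real phase space, and this could happen inside an island. In Section \ref{sec_cont} we exclude it by combining reversibility with the monotonicity of holomorphic functions that preserve $\HH$.
\end{Rem}

\noindent\textbf{Organization of the paper.} Section \ref{sec_real} describes the real level sets of $I$. Sections \ref{sec_curves} and \ref{sec_est} develop the theory of complex curves for an arbitrary analytic potential. Section \ref{sec_cont} continues them through the resonance zones, and Section \ref{sec_proof} proves Theorems \ref{thmC} and \ref{thmA}. The Appendix states the classical facts that we use.

\section{Real level sets of the first integral}\label{sec_real}

In this section $I$ satisfies {\bf(H1)}--{\bf(H2)}.

\begin{Lem}\label{analytic}
The functions $I$ and $V$ are real-analytic.
\end{Lem}
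\begin{proof}
By {\bf(H1)}, the Fourier coefficients satisfy $|\hat I(m,n)|\le Ce^{-s|n|}$. By \eqref{inv}, the functions $I(\cdot,b)$ extend to the same strip with the same bound, so also $|\hat I(m,n)|\le Ce^{-s|m|}$. Hence $I$ is analytic.

Given $b_0$, choose $a_0$ with $\partial_2I(b_0,f(b_0)-a_0)\ne0$. The continuous function $y=f(b)-a_0$ solves $I(b,y)=I(a_0,b)$, so it is analytic near $b_0$ by the implicit function theorem.
\end{proof}

Put $m(a)=\min I(a,\cdot)$ and $M(a)=\max I(a,\cdot)$.

\begin{Lem}\label{rotational}
We have $\max m<\min M$. For $\lambda\in(\max m,\min M)$, the set $\{I=\lambda,\ \partial_2I>0\}$ is $F$-invariant, and it is the graph of an orientation-preserving analytic diffeomorphism $\phi_\lambda$ of $\T$.
\end{Lem}
\begin{proof}
Suppose that $m(x_1)\ge M(x_2)$. The circle $F^2(\{x_2\}\times\T)$ lies in $\{I\le M(x_2)\}$, so it can meet $\{x_1\}\times\T$ only at the unique minimum point of $I(x_1,\cdot)$. However, the first coordinate of $F^2(x_2,b)$ is $f(b)-x_2$, which has degree two in $b$. So there are at least two intersection points, a contradiction.

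For $\lambda$ in the stated interval, $\{I=\lambda\}$ consists of two analytic graphs, distinguished by the sign of $\partial_2I$, and $F$ permutes them. Differentiating \eqref{inv} gives
\begin{equation}\label{der}
\partial_1I=-(\partial_2I)\circ F,
\end{equation}
so their slopes do not vanish. If $\phi$ defines one of them, the first coordinate of $F(a,\phi(a))$ is $\phi(a)$. Hence $\phi$ is injective and has degree $\pm1$. Degree $-1$ is impossible, since $F$ sends the homology class $(1,-1)$ to $(-1,-3)$. The slopes are thus positive, and \eqref{der} shows that $F$ preserves the sign of $\partial_2I$ on $\{I=\lambda\}$.
\end{proof}

\begin{Lem}\label{symmetric}
If $V$ is not constant, then $I(a,b)=I(b,a)$.
\end{Lem}
\begin{proof}
The exchange of $a$ and $b$ conjugates $F$ to $F^{-1}$, so $I^*(a,b)=I(b,a)$ is a first integral.

Each $\phi_\lambda$ preserves the smooth measure $da/\partial_2I(a,\phi_\lambda(a))$, and is therefore conjugate to a rotation. Its rotation number is continuous in $\lambda$. If it were a rational constant, a power of $F$ would be the identity on an open set, hence everywhere. This is impossible, as $F$ has infinite order in homology. So the rotation number is irrational for uncountably many $\lambda$, and $I^*$ is constant on the corresponding graphs. By analyticity, $dI\wedge dI^*\equiv0$.

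Suppose that $I$ is not constant on the diagonal $\Delta$. Near a point where $I|_\Delta$ has non-zero derivative, we can write $I^*=\Phi(I)$. Restricting to $\Delta$ gives $\Phi=\id$, and so $I^*=I$ everywhere.

Suppose instead that $I$ is constant on $\Delta$, and let $\psi=\id+V'$. The level set containing $\Delta$ also contains $F(\Delta)=\{(a,\psi(a))\}$ and $F^{-1}(\Delta)=\{(\psi(b),b)\}$. Over $a=\psi(b)$, it contains the points with second coordinates $a$, $\psi(a)$ and $b$. For all but finitely many $b\in\T$, the last two differ from $a$. By {\bf(H2)} they coincide. Thus $\psi$ is an involution of $\T$ of degree one with a fixed point. This forces $\psi=\id$, and $V$ is constant.
\end{proof}

For the rest of this section assume that $V$ is not constant. By \eqref{inv} and Lemma \ref{symmetric}, $I(a,b)$ is even in $b-\frac12f(a)$. Therefore
\begin{equation}\label{G}
I(a,b)=G\big(a,-\cos(b-\tfrac12f(a))\big),
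\end{equation}
where $G$ is real-analytic near $\T\times[-1,1]$. Condition {\bf(H2)} says that $\partial_2G\ne0$ on $\T\times[-1,1]$. Replacing $I$ by $-I$ if necessary, we assume $\partial_2G>0$. Then $m=G(\cdot,-1)$ and $M=G(\cdot,1)$.

We lift $\phi_\lambda$ as $\phi_\lambda=\frac12f+\delta_\lambda$ with $0<\delta_\lambda<\pi$. By symmetry, the graph of $\phi_\lambda^{-1}$ is the other component of $\{I=\lambda\}$, so $\phi_\lambda^{-1}=\frac12f-\delta_\lambda+2\pi k$ for some $k\in\Z$. The function $\phi_\lambda+\phi_\lambda^{-1}-2\,\id$ has mean zero, by a change of variables, and so has $V'$. Hence $k=0$, that is,
\begin{equation}\label{herman}
\phi_\lambda+\phi_\lambda^{-1}=f.
\end{equation}

\section{Deformations of complex curves}\label{sec_curves}

In this section and the next, $V$ is any real-analytic potential. We regard a complex curve $P$ as a bounded function on the torus $X=\T\times\R/\Z$, with a jump along $\{t=0\}$, and we write $L=\partial_t+P\partial_x$. By Proposition \ref{beltrami}, $L$ defines a complex structure on $X$.

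\begin{Pro}\label{basic}
Complex curves have the following properties.
\begin{enumerate}
\item[(i)] If $\delta_P(x)=\delta_{\tilde P}(x)$ for one $x$, then $P=\tilde P$.
\item[(ii)] For each $P$ and $x$, there is a family of complex curves through $P$, holomorphic with values in $C^0$, which is parametrized by the value of $\delta$ at $x$ in a neighborhood of $\delta_P(x)$.
\item[(iii)] If $\re\delta_P(x)\in\pi\Z$ for one $x$, then $\re\delta_P$ is constant.
\item[(iv)] The functions $\re P$ and $\im P$ attain their extrema on $\T\times\{0,1\}$. If the functions $\delta_{P_k}$ take values in a fixed compact subset of $\HH$, then a subsequence of $(P_k)$ converges uniformly to a complex curve.
\end{enumerate}
\end{Pro}
\begin{proof}
(i) The jumps cancel in $d=P-\tilde P$, so $d\in W^{1,p}(X)$ for some $p>2$. Moreover $Ld=-\tilde P_xd$. By Proposition \ref{beltrami}(iii), $d$ vanishes identically or nowhere.

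(ii) Fix $p>2$ close to $2$, and let $L^p_0\subset L^p(X)$ be the subspace of functions with mean zero. For small $d\in W^{1,p}(X)$, the function $P+d$ is a complex curve exactly when
\[
\mathcal F(d):=d_t+\big(Pd+\tfrac12d^2\big)_x=0 .
\]
The map $\mathcal F:W^{1,p}(X)\to L^p_0$ is holomorphic, with $D\mathcal F(0)=L+P_x$. As an operator into $L^p$, this is a compact perturbation of $L$, so it has index zero. Its range lies in $L^p_0$, so its kernel is non-trivial. A non-zero element of the kernel has no zeros, by Proposition \ref{beltrami}(iii). Hence the kernel has dimension one, and the range is $L^p_0$. The implicit function theorem gives a holomorphic one-parameter family whose tangent vector vanishes nowhere. This proves (ii).

(iii) The functions $-\overline{P(x,1-t)}$ and $P(x\mp2\pi t,t)\pm2\pi$ are again complex curves. These operations replace $\delta_P$ by $-\overline{\delta_P}$ and by $\delta_P\pm2\pi$. So for each $k\in\Z$ there is a complex curve $\tilde P$ with $\delta_{\tilde P}=2\pi k-\overline{\delta_P}$. If $\re\delta_P(x)=\pi k$, then (i) gives $\tilde P=P$.

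(iv) The function $P$ is holomorphic on $\T\times(0,1)$, so the maximum principle applies. In particular, the $P_k$ take values in a fixed compact subset of $\HH$. The functions $w_k=P_k-(\frac12-t)V'$ have no jump, and
\[
(\partial_t+P_k\partial_x)w_k=V'-(\tfrac12-t)V''P_k
\]
is uniformly bounded. By Proposition \ref{beltrami}(ii), $(w_k)$ is bounded in $W^{1,p}(X)$ for some $p>2$. A subsequence converges uniformly and weakly in $W^{1,p}$, which suffices to pass to the limit in \eqref{burgers}.
\end{proof}

By (i), an element of $\cM$ is determined by the value of its trace at one point.

\section{Uniform estimates for complex curves}\label{sec_est}

We need two estimates that remain valid when $\im P$ is small somewhere. Fix $\sigma>0$ such that $V$ is holomorphic near $\{|\im x|\le\sigma\}$.

\begin{Pro}\label{osc}
There is a constant $C_0=C_0(V)$ such that $\max\im P-\min\im P\le C_0$ for every complex curve $P$.
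\end{Pro}
\begin{proof}
We first construct curves whose rotation number $\omega$ has large imaginary part, as in \cite{CMS}. Let $\mathcal G_\omega$ be the Fourier multiplier equal to $(2\cos k\omega-2)^{-1}$ for $k\ne0$ and to $0$ for $k=0$. For large $\im\omega$ its modulus is at most $2e^{-|k|\im\omega}$. Hence
\[
v\longmapsto\mathcal G_\omega\big[V'\circ(\id+v)\big]
\]
is a contraction of a small ball in the space of bounded periodic holomorphic functions on $\{|\im z|<\sigma/2\}$. Its fixed point $v$ depends continuously on $\omega$, and tends to $0$ as $\im\omega\to\infty$. The Fourier series of $v$ converges on $\{|\im z|\le\im\omega+\sigma/4\}$, with a bound independent of $\omega$.

Put $u=\id+v$. The function $u(z+\omega)+u(z-\omega)-f(u(z))$ is constant. Multiplying it by $u'$ and integrating over a period shows that the constant is zero. Thus
\begin{equation}\label{hull}
u(z+\omega)+u(z-\omega)=f(u(z)),\qquad|\im z|\le\sigma/4 .
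\end{equation}

For large $\im\omega$, the function $u$ maps a periodic analytic curve $\Gamma\subset\{|\im z|<\sigma/8\}$ diffeomorphically onto $\R$. On the closed strip $\Sigma$ between $\Gamma-\omega$ and $\Gamma$, let $a(z)=u(z)$ and $b(z)=u(z+\omega)$. Then $b-a=\omega+O(1)$, the function $a$ is real on $\Gamma$, and $b$ is real on $\Gamma-\omega$.

For $0<t<1$, the function $(1-t)a+tb$ has positive imaginary part on $\Gamma$ and negative imaginary part on $\Gamma-\omega$, and it increases by $2\pi$ over a period. By the argument principle, it takes each real value $x$ at exactly one point $z(x,t)\in\Sigma$, and simply. The same holds for $t=0,1$, because $\im a<0<\im b$ inside $\Sigma$. Define $P_\omega=(b-a)\circ z$. Differentiating $x=a(z)+t(b-a)(z)$ gives Burgers' equation, and \eqref{hull} gives the jump condition. So $P_\omega$ is a complex curve, it depends continuously on $\omega$, and $|P_\omega-\omega|\le C$.

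By Brouwer's theorem there is $K$ such that, for each $x$, the map $\omega\mapsto P_\omega(x,0)$ takes every value with imaginary part greater than $K$. If $\max\im P>K$, then Proposition \ref{basic}(i) and (iv) show that $P=P_\omega$ for some $\omega$. We may therefore take $C_0=\max(K,2C)$.
\end{proof}

\begin{Pro}\label{local}
Let $(P_k)$ be a uniformly bounded sequence of complex curves. Suppose that $x_k\to x_0$ and $\im P_k(x_k,0)\ge2\ell>0$. Then, along a subsequence, the traces $\zeta_{P_k}$ extend to uniformly bounded holomorphic functions on a fixed disc centered at $x_0$.
\end{Pro}
\begin{proof}
\textbf{Step 1: an energy identity.} Let $P$ be a complex curve and $\rho=\im P$. A solution $g$ of $Lg=0$ has Jacobian $-\rho|g_x|^2$ with respect to $(x,t)$. Write $\re P=w+(\frac12-t)V'$. Both $w$ and $\rho$ belong to $W^{1,p}(X)$, so $\int_X dw\wedge d\rho=0$. Stokes' formula for the remaining term gives
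\begin{equation}\label{energy}
\iint_{\T\times[0,1]}\rho\,|P_x|^2\,dx\,dt=\int_\T\rho(x,0)V''(x)\,dx .
\end{equation}

\textbf{Step 2: an analytic set.} On $\R\times[0,1]$ put
\[
\Psi_0=(x-tP,\ x+(1-t)P).
\]
Both components are annihilated by $L$, and their imaginary parts are $-t\rho$ and $(1-t)\rho$. The map $\Psi_0$ is injective, since its value determines $P$, then $t$, then $x$. The jump condition reads $F(\Psi_0(x,1))=\Psi_0(x,0)$. Define
\[
\Psi(x,t)=\Psi_0(x,t)\quad(0\le t<1),\qquad\Psi(x,t)=F(\Psi_0(x,t+1))\quad(-1<t\le0),
\]
the latter where the second component of $\Psi_0(x,t+1)$ has imaginary part less than $\sigma$. Then $\Psi$ is continuous across $t=0$, so it is holomorphic for the complex structure defined by $L$. The imaginary part of its first component has the sign of $-t$. In particular $\Psi$ is injective.

Choose $\sigma'<\sigma$ such that $|\im f|<\ell/2$ on $\{|\im x|\le\sigma'\}$, and let
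\[
U=\{(a,b)\in\C^2:\ |\im a|<\sigma',\ \im b>\ell\}.
\]
On $\Psi^{-1}(U)$ we have $(1-|t|)\rho>\ell/2$, so $t$ stays away from $\pm1$. It follows that $\Psi:\Psi^{-1}(U)\to U$ is proper, and its image $\mathcal C_P$ is an analytic curve in $U$. Over a real point $a$, the only possible point of $\mathcal C_P$ is $(a,a+P(a,0))$.

\textbf{Step 3: passage to the limit.} By \eqref{energy}, the curves $\mathcal C_{P_k}$ have locally uniformly bounded area, and $\im b$ is uniformly bounded on them. By Proposition \ref{bishop}, we may assume that they converge to an analytic curve $\mathcal C$, and that $(x_k,x_k+P_k(x_k,0))\to(x_0,b_0)\in\mathcal C$.

The curve $\mathcal C$ cannot contain the half-plane $\{a=x_0\}\cap U$, so it meets this half-plane in a discrete set. Hence there are small discs $D$ and $D'$, centered at $x_0$ and $b_0$, such that $\mathcal C$ misses $\overline D\times\partial D'$. For large $k$ the same is true of $\mathcal C_{P_k}$, and then $\mathcal C_{P_k}\cap(D\times D')$ is a non-empty branched covering of $D$. It has at most one point over each real $a$, so its degree is one. It is thus the graph of a holomorphic function $g_k:D\to D'$, and $\zeta_{P_k}=-\cos(g_k-\frac12f)$ on $D\cap\R$.
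\end{proof}

\section{Continuation through the resonance zones}\label{sec_cont}

We return to {\bf(H1)}--{\bf(H2)}, with $V$ non-constant and $G$ as in \eqref{G}. For small $\eta>0$, consider the open elliptic neighborhoods of $[-1,1]$ given by
\[
E_j=\{-\cos\delta:\ |\im\delta|<j\eta\},\qquad j=1,2,3,4 .
\]
We fix $\eta$ so that $G$ is holomorphic near $\T\times\overline{E_4}$, with $\re\partial_2G>0$. Then for real $x$ the function $G(x,\cdot)$ is injective on the convex set $E_4$, and $\im G(x,\zeta)$ has the sign of $\im\zeta$. We also fix $\kappa>0$ such that the $\kappa$-neighborhood of $E_j$ lies in $E_{j+1}$ for $j\le3$.

\subsection{Compactness of admissible curves}
Fix a point $x_*\in\T$. We call $P\in\cM$ \emph{admissible at level $\lambda$} if $\zeta_P(x_*)\in E_1$ and
\[
G(x,\zeta_P(x))=\lambda\qquad\text{whenever }\zeta_P(x)\in E_1 .
\]
There is at most one such curve for each $\lambda$.

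\begin{Lem}\label{compact}
Let $P_k$ be admissible at level $\lambda_k$, and suppose that $\lambda_k\to\lambda\in G(x_*,E_1)$. Then $\zeta_{P_k}$ converges uniformly to a function that depends only on $\lambda$. If $\lambda$ is real, this function is real-valued. If $\im\lambda>0$, it is the trace of a curve admissible at level $\lambda$.
\end{Lem}
\begin{proof}
Write $\zeta_k=\zeta_{P_k}$. By Propositions \ref{basic}(iv) and \ref{osc}, the $P_k$ are uniformly bounded. Consider a subsequence and points $x_k\to x_0$ with $\zeta_k(x_k)\to w$. We claim that, along a further subsequence, the $\zeta_k$ have uniformly bounded holomorphic extensions to a disc centered at $x_0$.

If $w\notin E_1$, this is Proposition \ref{local}. If $w\in E_1$, then $G(x_0,w)=\lambda$. The implicit function theorem gives a holomorphic function $\Xi$ near $(x_0,\lambda)$, with values in $E_1$, such that $G(x,\Xi(x,\lambda'))=\lambda'$. In a fixed real interval around $x_0$, the set where $\zeta_k=\Xi(\cdot,\lambda_k)$ is closed and contains $x_k$ for large $k$. By admissibility it is also open. So it is the whole interval, and the claim follows.

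As $\T$ is compact, the claim implies that for large $k$ the $\zeta_k$ extend to a common strip with a common bound. By Montel's theorem they are relatively compact in $C(\T)$, and every limit is real-analytic. Applying the previous paragraph with $x_k=x_*$, we see that every limit equals $\Xi(\cdot,\lambda)$ near $x_*$. Hence the limit $\zeta$ is determined by $\lambda$, and it is real-valued if $\lambda$ is real.

We have $G(x,\zeta(x))=\lambda$ whenever $\zeta(x)\in E_1$. If $\im\lambda>0$, it follows that $\zeta$ avoids $[-1,1]$. By Proposition \ref{basic}(iv), a subsequence of $(P_k)$ converges to a complex curve $P$ with trace $\zeta$ and $0\le\re\delta_P\le\pi$. Since $\zeta(x_*)\notin\R$, Proposition \ref{basic}(iii) gives $P\in\cM$.
\end{proof}

\subsection{The continuation result}
Let $\Lambda=[\min m,\max M]$ be the range of $I$.

\begin{Pro}\label{cont}
There are a complex neighborhood $\mathcal O$ of $\Lambda$ and a continuous function $Z:\T\times\mathcal O\to\C$ such that:
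\begin{enumerate}
\item[(a)] $Z(x,\cdot)$ is holomorphic, and real on $\mathcal O\cap\R$;
\item[(b)] for $\lambda\in\mathcal O\cap\HH$, the function $Z(\cdot,\lambda)$ is the trace of an element of $\cM$;
\item[(c)] $Z(x,G(x,\zeta))=\zeta$ for all $x\in\T$ and all $\zeta$ in a complex neighborhood of $[-1,1]$.
\end{enumerate}
\end{Pro}
\begin{proof}
\textbf{Step 1: starting the family.} Fix $\lambda_0\in(\max m,\min M)$. For real $\lambda$ near $\lambda_0$, the equation
\[
x+(1-t)P=\phi_\lambda(x-tP)
\]
has a unique real solution $P_\lambda(x,t)$, because $1-t+t\phi_\lambda'>0$. It solves Burgers' equation, and by \eqref{herman} it satisfies the jump condition. By the implicit function theorem it extends holomorphically in $\lambda$, and for real $\lambda$
\[
\partial_\lambda P_\lambda=\frac{\partial_\lambda\phi_\lambda}{1-t+t\phi_\lambda'}>0 .
\]
Thus $P_\lambda\in\cM$ for $\lambda\in\HH$ near $\lambda_0$. The traces define a function $Z$ near $\lambda_0$ which satisfies (a), (b) and
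\begin{equation}\label{level}
G(x,Z(x,\lambda))=\lambda .
\end{equation}
Let $J\ni\lambda_0$ be the largest open interval along which $Z$ continues, with properties (a) and (b), to a union of discs centered on $J$. We shall prove that $J\supset\Lambda$.

\textbf{Step 2: monotonicity.} The function $Z(x,\cdot)$ is real on $J$ and sends nearby points of $\HH$ into $\HH$. It is therefore strictly increasing on $J$. Consequently $\{\lambda\in J:Z(x,\lambda)\in E_4\}$ is an interval containing $\lambda_0$, and \eqref{level} holds on all of it by analyticity. In other words, a trace which has left the neighborhood of the real phase space cannot return to it. This has two consequences.

First, $Z(x,\cdot)$ can take the values $-1$ and $1$ on $J$ only at $m(x)$ and $M(x)$, respectively. Hence
\begin{equation}\label{inside}
Z(x,\lambda)\in[-1,1]\qquad\text{for }\lambda\in J\cap[m(x),M(x)].
\end{equation}

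Second, each $\lambda_1\in J$ is the center of a disc on which
\begin{equation}\label{near}
\eqref{level}\text{ holds whenever }Z(x,\lambda)\in E_3 .
\end{equation}
Indeed, take a disc on which $Z(x,\cdot)$ oscillates by less than $\kappa$ for every $x$. If $Z(x,\cdot)$ meets $E_3$ there, it stays in $E_4$, and \eqref{level} extends from the real diameter.

\textbf{Step 3: crossing an endpoint.} Suppose that $\lambda_*=\inf J\ge\min m$. Choose $x_*$ with $m(x_*)=\min m$. By \eqref{inside} and \eqref{near}, the curves in (b) are admissible at level $\lambda$ for all $\lambda\in\HH$ close enough to a point of $(\lambda_*,\lambda_0]$. So $\lambda_*$ is a limit of admissible levels, and $\lambda_*\in G(x_*,[-1,1])$. Let $Z_*$ be the limit given by Lemma \ref{compact}. By the same lemma, there is a disc $D\Subset G(x_*,E_1)$ centered at $\lambda_*$ such that
\begin{equation}\label{close}
\|\zeta_P-Z_*\|_\infty<\kappa\qquad\text{for every $P$ admissible at a level in $D$.}
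\end{equation}

Put $Y=\{x:Z_*(x)\in E_2\}$ and $D^+=D\cap\HH$. Let $\mathcal D$ be the set of $\lambda\in D^+$ for which there is a curve $P$, admissible at level $\lambda$, with
\begin{equation}\label{onY}
G(x,\zeta_P(x))=\lambda\qquad\text{for all }x\in Y .
\end{equation}
This makes sense, since \eqref{close} gives $\zeta_P(Y)\subset E_3$. The set $\mathcal D$ is closed in $D^+$ by Lemma \ref{compact}, and it has non-empty interior by \eqref{near}.

Let $\lambda\in D^+$ belong to the closure of this interior, and let $P$ be the corresponding curve. By Proposition \ref{basic}(ii), $P$ lies in a holomorphic family $P_{\lambda'}\in\cM$ parametrized by $\lambda'=G(x_*,\zeta_{P_{\lambda'}}(x_*))$. Restrict $\lambda'$ to a small disc about $\lambda$ on which $\|\zeta_{P_{\lambda'}}-Z_*\|_\infty<\kappa$. For $\lambda'\in\mathcal D$, Proposition \ref{basic}(i) shows that $P_{\lambda'}$ is the admissible curve. Thus \eqref{onY} holds for $(P_{\lambda'},\lambda')$ on a non-empty open subset of the disc, and hence on the whole disc. Every $x$ with $\zeta_{P_{\lambda'}}(x)\in E_1$ belongs to $Y$, so all these curves are admissible. Therefore $\lambda$ is an interior point of $\mathcal D$. By connectedness, $\mathcal D=D^+$.

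The traces of the admissible curves depend holomorphically on $\lambda\in D^+$. By Lemma \ref{compact} they extend continuously to the real diameter of $D$, uniformly in $x$ and with real values. Schwarz reflection now continues $Z$ to $D$, with properties (a) and (b). This contradicts the maximality of $J$, so $\inf J<\min m$. The same argument, with $M(x_*)=\max M$, gives $\sup J>\max M$.

Finally, \eqref{level} and \eqref{inside} give (c) for $\zeta\in[-1,1]$. It extends by analyticity to a neighborhood of $[-1,1]$ independent of $x$.
\end{proof}

\section{Proofs of the main theorems}\label{sec_proof}

\subsection{Proof of Theorem \ref{thmC}}
The potential is analytic by Lemma \ref{analytic}. If it is constant, all constants in $\HH$ are complex curves, and by Proposition \ref{basic}(i) there are no others. The theorem is then clear, so assume that $V$ is not constant.

Fix $x_0\in\T$. The map $P\mapsto\zeta_P(x_0)$ is injective on $\cM$. Its image is open by Proposition \ref{basic}(ii), and non-empty by Proposition \ref{cont}. To show that it is closed in $\HH$, let $P_k\in\cM$ and $\zeta_{P_k}(x_0)\to w\in\HH$. The $P_k$ are uniformly bounded by Proposition \ref{osc}.

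Suppose that $\zeta_{P_k}(x_k)$ approaches $[-1,1]$ along a subsequence, for some points $x_k$. Then $\lambda_k=G(x_k,\zeta_{P_k}(x_k))$ lies in $\HH$ and approaches $\Lambda$. By Proposition \ref{cont}(c), $Z(x_k,\lambda_k)=\zeta_{P_k}(x_k)$ for large $k$. By (b) and uniqueness, $\zeta_{P_k}=Z(\cdot,\lambda_k)$. Then (a) shows that $w$ is real, a contradiction.

Hence the $\delta_{P_k}$ take values in a compact subset of $\HH$. A subsequence of $(P_k)$ converges to a complex curve $P$ with $\zeta_P(x_0)=w$, and $P\in\cM$ by Proposition \ref{basic}(iii). So the image is all of $\HH$.

For each $x$, the correspondence $\zeta_P(0)\mapsto\zeta_P(x)$ is now a bijection of $\HH$. It is holomorphic by Proposition \ref{basic}(ii), so it is a real M\"obius transformation. By Proposition \ref{osc} it fixes $\infty$. This proves \eqref{affine}.\qed

\subsection{Proof of Theorem \ref{thmA}}
We have seen that Suris potentials have integrals satisfying {\bf(H1)}--{\bf(H2)}. Conversely, let $I$ satisfy these conditions. Constants are Suris potentials, so assume that $V$ is not constant.

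By \eqref{affine} and Proposition \ref{cont}(b), we have $Z(x,\lambda)=A(x)Z(0,\lambda)+B(x)$ for $\lambda\in\mathcal O\cap\HH$, and by continuity for $\lambda\in\Lambda$. Take $x=a$ and $\lambda=I(a,b)$. Using \eqref{G} and Proposition \ref{cont}(c), we obtain
\begin{equation}\label{harmonic}
K(a,b):=-Z(0,I(a,b))=\frac{\cos(b-\frac12f(a))+B(a)}{A(a)} .
\end{equation}
Thus $K$ is a trigonometric polynomial of degree one in $b$. By Lemma \ref{symmetric} it is symmetric, so it also has degree at most one in $a$. The same is then true of its coefficient of $e^{ib}$, which equals $e^{-ia}e^{-iV'(a)/2}/(2A(a))$. Therefore
\[
\frac{e^{-iV'(a)/2}}{A(a)}=Q(e^{ia})
\]
for a polynomial $Q$ of degree at most two.

The left-hand side does not vanish and has winding number zero, so $Q$ has no zero in the closed unit disc. The harmonic function $\arg Q$ has boundary values $-V'/2$, whose mean is zero. Hence $Q(0)>0$, and $R=Q/Q(0)$ satisfies \eqref{suris}.

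Finally, $1/A(a)=Q(0)|R(e^{ia})|$, so $K-Q(0)I_{\alpha,\beta}$ does not depend on $b$. Being symmetric, it is constant. Since $Z(0,\cdot)$ is strictly increasing on $\Lambda$, \eqref{harmonic} shows that $I$ is a function of $I_{\alpha,\beta}$.\qed

\appendix
\section{Beltrami equations and analytic sets}

Let $P$ be a measurable function on $X=\T\times\R/\Z$ with values in a compact set $\mathcal K\subset\HH$, and let $L=\partial_t+P\partial_x$. In the coordinate $z=x-it$,
\[
L=(P+i)(\partial_{\bar z}-\mu\,\partial_z),\qquad\mu=\frac{i-P}{i+P},\qquad\|\mu\|_\infty<1 .
\]
The following facts are standard, see \cite{AIM}.

\begin{Pro}\label{beltrami}
\leavevmode
\begin{enumerate}
\item[(i)] There is a complex structure on $X$ whose local holomorphic functions are the continuous $W^{1,2}_{\rm loc}$ solutions of $Lw=0$.
\item[(ii)] There is $p_0=p_0(\mathcal K)>2$ such that, for $2\le p\le p_0$, the operator $L:W^{1,p}(X)\to L^p(X)$ is Fredholm of index zero. If $w\in W^{1,2}$ and $Lw\in L^p$, then $\|\nabla w\|_p\le C(\mathcal K)\|Lw\|_p$.
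\item[(iii)] (Similarity principle) Let $p>2$, $w\in W^{1,p}(X)$ and $Lw=gw$ with $g\in L^p$. Then $w$ vanishes identically or nowhere.
\end{enumerate}
\end{Pro}

Assertion (i) follows from the measurable Riemann mapping theorem and Stoilow factorization. For (ii), write $L=(P+i)(1-\mu S)\partial_{\bar z}$, where $S$ is the periodic Beurling transform. Its $L^p$ norm tends to $1$ as $p\to2$, so $1-\mu S$ is invertible for $p$ near $2$. For (iii), solve $Lh=g$ locally with $h$ continuous. Then $we^{-h}$ is holomorphic. So the zeros of a non-trivial $w$ are isolated and have indices of one sign, while the indices of a function on a closed surface add up to zero.

We also use Bishop's compactness theorem \cite{Bishop}, see also \cite{Chirka}.

\begin{Pro}\label{bishop}
Let $(\mathcal C_k)$ be analytic subsets of pure dimension one in an open set $U\subset\C^2$, with locally uniformly bounded area. Then a subsequence converges, as closed subsets of $U$, to an analytic subset of pure dimension one or to the empty set.
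\end{Pro}

\end{document}
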